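\documentclass[10pt, leqno]{article}
\usepackage{amsmath, amssymb}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Bx}{\operatorname{Box}}

\title{Manin's conjecture for quintic del Pezzo threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
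\maketitle

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth quintic del Pezzo threefold over every number field. For smooth metrics the error term saves a power of the height. The exceptional set consists of the points on rational lines. It is thin and Zariski dense, and we also count its points, which make up a positive proportion of the total.

The proof combines the geometry of numbers with a level of distribution estimate for the cone over a Veronese surface, whose Fourier transform over a finite field can be computed exactly.
\end{abstract}

Let $k$ be a number field of degree $n$, and let $X$ be a {\itshape quintic del Pezzo threefold} over $k$, that is, a smooth section of $\Gr(2,5) \subset \PP^9$ by three hyperplanes. It is a Fano threefold of geometric Picard rank one, with $\omega_X^{-1} \cong \cO_X(2)$. Fix an adelic metric on $\cO_X(1)$, with height $H$ and Tamagawa measure $\tau$, and for $\Omega \subseteq X(k)$ put
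\[
N(\Omega, B) := \#\{P \in \Omega : H(P) \leq B\}.
\]
Let $Z \subset X(k)$ be the set of points lying on a line of $X$ defined over $k$. Our results are as follows.

\begin{theorem}\label{thm:main}
The set $Z$ is thin, and for every continuous function $f$ on $X(\A)$ we have
\begin{equation}\label{eq:main}
\sum_{\substack{P \in X(k) \setminus Z \\ H(P) \leq B}} f(P) = \Big( \frac12 \int_{X(\A)} f \, d\tau + o(1) \Big) B^2.
\end{equation}
If the metric is smooth, then
\[
N(X(k) \setminus Z, B) = \tfrac12 \tau(X(\A)) B^2 + O\big(B^{2 - \frac{1}{100n}}\big).
\]
\end{theorem}

For each $k$-line $L \subset X$, Schanuel's theorem \cite{Schanuel, Peyre95} gives $N(L(k), B) \sim c_L B^2$ with $c_L > 0$.

\begin{theorem}\label{thm:lines}
The series $\sum_L c_L$ converges, and for every nonempty Zariski open $X^\circ \subseteq X$ we have
\[
N(X^\circ(k), B) \sim \Big( \tfrac12 \tau(X(\A)) + \sum_{L \cap X^\circ \neq \emptyset} c_L \Big) B^2.
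\]
The sum on the right is never empty.
\end{theorem}

The height $H^2$ is anticanonical, and Peyre's invariants are $\alpha(X) = \frac12$ and $\beta(X) = 1$. So Theorem \ref{thm:main} is the conjecture of Manin and Peyre \cite{FMT, Peyre95} for $X$, in the thin set form of \cite{Peyre03} and \cite[Conjecture 1.4]{BL}. Browning and Loughran \cite{BL} showed that a dense family of lines prevents Peyre's constant from being correct for all heights on a fixed open set, and Lehmann and Tanimoto \cite{LT} identified the lines as the geometric exceptional set for Fano threefolds of this type. Theorem \ref{thm:lines} determines the excess exactly, for every height.

We know of no earlier asymptotic formula for any quintic del Pezzo threefold; over $\Q$, Salberger's general dimension growth theorem \cite{Salberger} gives $O(B^{3+\epsilon})$. Indeed we know of no published proof of the conjecture for a Fano threefold of geometric Picard rank one other than $\PP^3$ and the quadrics. The thin set version has been proved for certain Fano varieties of higher rank, for example in \cite{BHB, BBH, BBDG}.

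Among the smooth linear sections of $\Gr(2,5)$ of dimension at least three, the threefolds were the remaining case. The Grassmannian itself is covered by \cite{FMT}. The fourfold and the fivefold are compactifications of vector groups \cite{DKM}, so that \cite{CLT} applies, but the smooth threefold is not. Geometrically it compactifies $\mathrm{PGL}_2/S_4$, and this disconnected stabilizer also puts it outside the recent theorems of Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}. For quintic del Pezzo surfaces see \cite{dlB, BD, HBL}.

We describe the proof when $k = \Q$.

\begin{enumerate}
\item A point of $X$ of height about $B$ is a rank two sublattice of $\mathbb{Z}^5$ of covolume about $B$. As in Schmidt's count of subspaces \cite{Schmidt}, we detect it by its short vectors. If the lattice is not too skew, the number of its vectors of size $T$ is close to a constant times $T^2/B$, provided that $T$ is a little larger than $B^{1/2}$.

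\item Conversely, a vector $x$ outside a certain cone $C$ of codimension two lies in exactly one of these lattices. The Pl\"ucker coordinates of that lattice are cubic forms $\Phi(x)$ which define $C$. So we must count the vectors of size $T$ for which the entries of $\Phi(x)$ have greatest common divisor about $T^3/B$.

\item This modulus is slightly larger than $T$, so we need a {\itshape level of distribution} beyond the side of the box. We obtain it from Poisson summation and an exact Fourier transform over finite fields, using the technique of Taniguchi and Thorne \cite{TT1}.

\item It remains to bound the number of skew lattices. These are rare unless their shortest vector lies on $C$, and in that case the point lies on a rational line. This is how $Z$ separates itself from the count.
\end{enumerate}

{\itshape Organization of this paper.} Section \ref{sec:geom} collects the geometry and the local measures. Sections \ref{sec:planes} and \ref{sec:cusp} contain the geometry of numbers, and Section \ref{sec:ld} proves the level of distribution. In Section \ref{sec:twoways} we evaluate one weighted sum in two ways, and in Section \ref{sec:conclusion} we deduce the theorems.

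\medskip
{\itshape Remark.} We have not optimized the exponent $\frac{1}{100n}$. In particular, we use only the size of the Fourier transform in Lemma \ref{lem:fourier}, and not the fact that it usually vanishes.

\medskip
{\itshape Notation.} We write $d_k$ for the discriminant of $k$ and $\A$ for its adeles. Absolute values are normalized by $d(ax) = |a|_v \, dx$. The measure on $k_v$ is Lebesgue measure, twice Lebesgue measure, or gives $\cO_v$ volume $1$, according as $v$ is real, complex or finite. Thus $\A/k$ has volume $|d_k|^{1/2}$. For vectors we put $\|x\|_v = \max_i |x_i|_v$ and $H(x) = \prod_v \|x\|_v$.

For an idele $b$, let $|b| = \prod_v |b|_v$ and $\Bx(b) = \{x \in \A^m : \|x\|_v \leq |b|_v \text{ for all } v\}$. We often use the standard estimates
\begin{equation}\label{eq:box}
\#\big(k^m \cap (z + \Bx(b))\big) \ll (1 + |b|)^m, \qquad \#\big((k^m \setminus 0) \cap \Bx(b)\big) \ll |b|^m,
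\end{equation}
the last set being empty if $|b| < 1$. For $T > 0$, let $t(T)$ be the idele of norm $T$ which is a positive real number at one fixed archimedean place and $1$ elsewhere.

{\itshape Smooth} means $C^\infty$ at archimedean places and locally constant at finite places. A {\itshape test function} is a smooth function of compact support. The value of $\epsilon > 0$ may change from line to line. Implied constants may depend on $\epsilon$ and on all fixed data.

\section{The net of alternating forms and its basic properties}\label{sec:geom}

Let $W = k^5$. The hyperplanes defining $X$ are alternating forms $a_1, a_2, a_3$ spanning a space $A \subset \wedge^2 W^\vee$, and $X$ parametrizes the planes in $W$ on which all of them vanish. (Every $k$-form of the complex quintic del Pezzo threefold arises in this way; see \cite{IKTT}.) Let $U$ be the tautological bundle on $X$, with fibres $U_P \subset W$, so that $\det U = \cO_X(-1)$. Define a cubic map
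\[
\Phi(x) := a_1(x, \cdot) \wedge a_2(x, \cdot) \wedge a_3(x, \cdot) \in \wedge^3 W^\vee \cong \wedge^2 W.
\]
Let $C \subset W$ be its zero scheme and $\Sigma \subset \PP(W)$ the corresponding projective scheme. For $x \in W$, let $K_x$ be the common kernel of the three forms $a_i(x, \cdot)$.

The following facts are classical (see for example \cite{FN, IKTT}), and we include their short proofs.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item[(a)] The quadratic map $\nu(a) = \frac12 a \wedge a \in \wedge^4 W^\vee \cong W$ gives an isomorphism of schemes $\PP(A) \to \Sigma$. The surface $\Sigma$ contains no line and lies in no hyperplane.
\item[(b)] If $x \notin C$, there is a unique $P(x) \in X$ with $x \in U_{P(x)}$, and $\Phi(x)$ is its Pl\"ucker vector.
\item[(c)] If $[x] \in \Sigma$, then $\dim K_x = 3$ and $L_x := \{P : x \in U_P\}$ is a line. This is a bijection between $\Sigma(k)$ and the $k$-lines of $X$. The $k$-lines are Zariski dense, and $Z$ is thin.
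\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\bar k$. Every nonzero $a \in A$ has rank $4$. For otherwise $\ker a$ has dimension $3$ and contains a plane belonging to $X$, and $X$ is singular at that point. Thus $\ker a$ is spanned by $\nu(a)$. Two independent forms in $A$ cannot have the same kernel $\langle x \rangle$, since their pencil on $W/\langle x \rangle$ would contain a degenerate form. So for $x \neq 0$ the map $a \mapsto a(x, \cdot)$ has rank at least $2$.

Locally on $\PP(W)$ we can therefore split off an invertible $2 \times 2$ block of this map. This identifies $\Sigma$ with the incidence scheme $\{([a],[x]) : a(x,\cdot) = 0\}$, which is the graph of $\nu$. Since $\nu$ is quadratic, $\Sigma$ contains no line.

Suppose a nonzero linear form $\xi$ vanishes on $\Sigma$. Then the restrictions of the forms in $A$ to $\ker \xi$ are all degenerate, and they give a plane in the Klein quadric. Hence they have either a common kernel vector $x$ or a common isotropic $3$-space. The first case gives $\dim K_x \geq 4$, and the second gives a plane in $\Sigma$. Both are impossible, which proves (a).

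A plane containing $x$ belongs to $X$ exactly when it lies in $K_x$. This proves (b) and the first assertion of (c). Every line in $\Gr(2,5)$ consists of the planes between a $1$-space and a $3$-space, so the lines of $X$ are the $L_x$.

The universal line is a $\PP^1$-bundle over $\Sigma \cong \PP^2$. It is finite over $X$, because $\Sigma$ contains no line, and hence it surjects onto $X$. This gives the density. It has Picard rank two, so the map is not an isomorphism, and therefore has degree greater than one. Thus $Z$ is thin.
\end{proof}

We record four further pieces of structure.

\begin{enumerate}
\item ({\itshape Heights.}) Write $h_v$ for the norm on $\det U$ dual to the given metric. Then $H(P) = \prod_v h_v(p)$ for any Pl\"ucker vector $p$ of $P$. We have $h_v \asymp \|\cdot\|_v$, with equality for almost all $v$. {\itshape Until Section \ref{sec:conclusion} we assume that the metric is smooth.}

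\item ({\itshape Bad places.}) Fix a finite set $S$ of places containing the archimedean ones and those dividing $2d_k$, and put $k_S = \prod_{v \in S} k_v$. We take $S$ so large that $\cO_S$ is principal, that $h_v = \|\cdot\|_v$ outside $S$, and that the $a_i$ and Lemma \ref{lem:geom}(a) extend over $\cO_S$. Every nonzero $x \in k^m$ can then be scaled so that
\begin{equation}\label{eq:scale}
\|x\|_v = 1 \ \ (v \notin S), \qquad \|x\|_v \asymp |t(H(x))|_v \ \ (v \in S).
\end{equation}

\item ({\itshape Local densities.}) Let $v \notin S$ correspond to the prime $\fp$, of norm $q$. For $e \geq 1$, the number of primitive $x$ modulo $\fp^e$ with $\Phi(x) \equiv 0$ is
\begin{equation}\label{eq:count}
\#\PP^2(\cO_v/\fp^e) \cdot \#(\cO_v/\fp^e)^\times = (1 - q^{-3}) q^{3e}.
\end{equation}
Summing over the valuation of $x$, we obtain for $\operatorname{Re} s < \frac53$ that
\begin{equation}\label{eq:igusa}
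\begin{split}
\int_{\cO_v^5} \|\Phi(x)\|_v^{-s} \, dx
&= \frac{1 - q^{-5} + (1 - q^{-3})(1 - q^{-s}) \sum_{e \geq 1} q^{e(s-2)}}{1 - q^{3s-5}} \\
&= \frac{(1 - q^{-2})(1 - q^{s-5})}{(1 - q^{s-2})(1 - q^{3s-5})}.
\end{split}
\end{equation}

\item ({\itshape Measures.}) For $P \in X(k_v)$, let $\mu_{P,v}$ be the measure $h_v(e_1 \wedge e_2) \, dy_1 dy_2$ on $U_P$, where $y_1, y_2$ are the coordinates in any basis $e_1, e_2$. An isomorphism $\iota \colon \omega_X \to (\det U)^{\otimes 2}$ metrizes $\omega_X$, and so defines local Tamagawa measures $\tau_v$. By the product formula, the global measure does not depend on $\iota$.
\end{enumerate}

\begin{lemma}\label{lem:measure}
We can choose $\iota$ so that, for every $v$ and every measurable $F \geq 0$,
\begin{equation}\label{eq:fibre}
\int_{W(k_v)} \frac{F(x)}{h_v(\Phi(x))} \, dx = \int_{X(k_v)} \int_{U_P} F \, d\mu_{P,v} \, d\tau_v(P).
\end{equation}
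\end{lemma}

\begin{proof}
The map from the total space of $U$ to $W$ is an isomorphism over $W \setminus C$. On this total space, $\Phi$ is a section of the pullback of $\det U$. So is the volume form $dx$, through $\omega_X \otimes (\det U)^\vee \cong \det U$. Their ratio is a unit on $W \setminus C$. It is constant, since $C$ has codimension two, and we scale $\iota$ to make it $1$.

Take local coordinates $z$ on $X$ and a frame $e_1, e_2$ of $U$, with $p = e_1 \wedge e_2$. Write $dx = j \, dz \, dy$, $\Phi(x) = e \, p$ and $\iota(dz) = u \, p^{\otimes 2}$, so that $ju = e$. Then the measures on both sides of \eqref{eq:fibre} equal $dz \, dy / (|u|_v h_v(p))$.
\end{proof}

For $v \notin S$, take $F$ to be the indicator function of $\cO_v^5$. By \eqref{eq:igusa} we get $(1 - q^{-1}) \tau_v(X(k_v)) = 1 - q^{-4}$. Let $\zeta_S$ be the Dedekind zeta function without its factors in $S$, and put $\tau_S = \prod_{v \in S} \tau_v$. For a function $f$ on $X(k_S)$, Peyre's definition of $\tau$ \cite{Peyre95} now reads
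\begin{equation}\label{eq:peyre}
\int_{X(\A)} f \, d\tau = |d_k|^{-3/2} R \int_{X(k_S)} f \, d\tau_S, \qquad R := \frac{\operatorname{Res}_{s=1} \zeta_S(s)}{\zeta_S(4)}.
\end{equation}

\section{Counting vectors in a plane}\label{sec:planes}

For a plane $V \subset k^m$, let $H(V)$ be the height of its Pl\"ucker vector. Let $\lambda$ be the least height of a nonzero vector of $V$, attained at $x_V$, and put $\lambda' = H(V)/\lambda$. The adelic form of Minkowski's second theorem \cite{BV} provides two independent vectors of $V$ whose heights have product $\ll H(V)$. Hence $\lambda \ll \lambda'$, and $V$ has a basis of vectors of height $\ll \lambda'$.

\begin{lemma}\label{lem:plane}
For any idele $b$, the set $\Bx(b)$ contains $O(|b|/\lambda)$ nonzero multiples of $x_V$. It contains $O(|b|^2/H(V))$ vectors of $V \setminus k x_V$, and none of these unless $|b| \gg \lambda'$.
\end{lemma}

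\begin{proof}
Complete $x_V$ to a basis $x_V, x'$, and put $r_v = \|x_V\|_v$ and $r_v' = \|x_V \wedge x'\|_v / r_v$. Choose $z_v$ so that $x' - z_v x_V$ vanishes in a coordinate where $x_V$ is largest. Then
\[
\|\alpha x_V + \beta x'\|_v \asymp \max\big( |\alpha + z_v \beta|_v r_v, \ |\beta|_v r_v' \big),
\]
with equality at the finite places, and $\prod r_v = \lambda$, $\prod r_v' = \lambda'$. Now apply \eqref{eq:box}. The case $\beta = 0$ gives the first claim. There are $O(|b|/\lambda')$ choices of $\beta \neq 0$, and none unless $|b| \gg \lambda' \gg \lambda$. Each of them allows $O(|b|/\lambda)$ choices of $\alpha$.
\end{proof}

For $P \in X(k)$ we write $\lambda(P)$, $\lambda'(P)$ and $x_P$ for these data attached to $U_P$. Note that $H(U_P) \asymp H(P)$, and that $x_P \in C$ implies $P \in Z$.

Fix a test function $\phi$ on $W(k_S)$ supported in $\prod_{v \in S} (W \setminus C)(k_v)$. For $T \geq 1$ and $t = t(T)$, define
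\begin{equation}\label{eq:theta}
\theta(P) := \sum_{x \in U_P \cap \cO_S^5} \phi(x/t), \qquad f_\phi(P) := \int_{U_P(k_S)} \phi \prod_{v \in S} d\mu_{P,v}.
\end{equation}
The second formula defines a smooth function on $X(k_S)$.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item[(a)] We have $\theta(P) \ll T^2/H(P) + T/\lambda(P)$.
\item[(b)] If $x_P \in C$, then $\theta(P) \ll T^2/H(P)$, and $\theta(P) = 0$ unless $T \gg \lambda'(P)$.
\item[(c)] If $T \geq \lambda'(P)$, then for every $J > 0$ we have
\[
\theta(P) = \frac{T^2}{|d_k| H(P)} \Big( f_\phi(P) + O_J\big( (\lambda'(P)/T)^J \big) \Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{lem:plane}, since $\phi$ vanishes on $C$.

For (c) we apply Poisson summation on $U_P(\A)$. The subgroup $U_P(k)$ has covolume $|d_k| H(P)$ for the measure $\prod_v \mu_{P,v}$, so the zero frequency gives the main term.

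At each place, project $U_P$ onto two coordinates whose Pl\"ucker minor is largest. This identifies $U_P(k_v)$ with $k_v^2$, preserving norms exactly at finite places and up to bounded factors at the others. The function $\phi$ becomes a function $F$ whose support, derivatives and modulus of local constancy are bounded independently of $P$. The group $U_P(k)$ becomes $k^2 g$ for some $g \in \mathrm{GL}_2(\A)$ with $|\det g| = H(U_P)$.

The dual group is obtained from $k^2 g$ by applying $(y_1, y_2) \mapsto (-y_2, y_1)$ and dividing by $\det g$. Its nonzero elements $\eta$ therefore satisfy $\prod_v \|t\eta\|_v \gg T/\lambda'(P)$. At the finite places, $\widehat F$ is supported in a fixed compact open subgroup. The vectors $t\eta$ lying in this subgroup form a lattice at the archimedean places, whose nonzero vectors have Euclidean length $\gg (T/\lambda'(P))^{1/n}$. The rapid decay of $\widehat F$ gives the error term.
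\end{proof}

\section{Planes containing a short vector}\label{sec:cusp}

We begin with the points on lines.

\begin{lemma}\label{lem:lines}
\begin{enumerate}
\item[(a)] For $[x] \in \Sigma(k)$ we have $N(L_x(k), B) \ll 1 + B^2 H(x)^{-5/2}$. The lines $L_x$ with $Y_1 \leq H(x) \leq Y_2$ together contain $O(B^2/Y_1 + Y_2^{3/2})$ points of height at most $B$.
\item[(b)] The number of $P \in Z$ with $H(P) \asymp B$ and $\lambda(P) \geq Y$ is $O(B^2/Y + B^{9/2} Y^{-6})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $\PP(A)$, the spaces $K_{\nu(a)}$ form the kernel of a surjection
\[
W \otimes \cO \to (A/\cO(-1))^\vee \otimes \cO(2),
\]
so they have determinant $\cO(-3)$. The line $L_x$ is the projectivization of the plane $x \wedge K_x \subset \wedge^2 W$. As $x$ spans $\cO(-2)$, these planes form a bundle with determinant $\cO(-5)$. By functoriality of heights, $H(x \wedge K_x) \asymp H(a)^5 \asymp H(x)^{5/2}$ for $x = \nu(a)$.

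The first bound now follows from \eqref{eq:scale} and Lemma \ref{lem:plane}. The second follows by dyadic summation, since $\Sigma(k)$ has $O(Y^{3/2})$ points of height at most $Y$.

(b) Choose a basis $x_1, x_2$ of $U_P$ with heights $\ll B/Y$, scaled as in \eqref{eq:scale}. By Lemma \ref{lem:geom},
\[
\Phi(\alpha x_1 + \beta x_2) = e(\alpha, \beta) \, x_1 \wedge x_2
\]
for a nonzero binary cubic form $e$. Comparing the heights of the coefficient vectors gives $H(e) H(P) \ll (B/Y)^3$.

Since $P \in Z$, the form $e$ has a rational root $(\alpha : \beta)$, and any such root has height $\ll H(e)$. So $P \in L_x$ for $x = \alpha x_1 + \beta x_2$, where
\[
Y \leq H(x) \ll H(e) B/Y \ll B^3 Y^{-4}.
\]
Now apply (a).
\end{proof}

If the shortest vector is not on $C$, then it determines $P$. It must be close to $C$, either modulo an ideal or at the places of $S$, and we can bound the number of such vectors by a covering argument.

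\begin{proposition}\label{prop:cusp}
The number of $P \in X(k)$ with $H(P) \asymp B$, $\lambda(P) \leq Y$ and $x_P \notin C$ is $O(Y^2 B^{1+\epsilon})$.
\end{proposition}

\begin{proof}
By dyadic subdivision we may assume $\lambda(P) \asymp Y$, so that $Y \ll B^{1/2}$. Scale $x = x_P$ as in \eqref{eq:scale}, and put $t = t(Y)$ and $\eta_v = \|\Phi(x/t)\|_v$. Then $\eta_v \leq 1$ outside $S$ and $\eta_v \ll 1$ on $S$. By Lemma \ref{lem:geom}(b), $\prod_v \eta_v \asymp G^{-1}$, where
\[
1 \ll G := Y^3/B \ll Y.
\]

The $\eta_v$ with $v \notin S$ are determined by an ideal of $\cO_S$ of norm $\ll G$, and the others satisfy $G^{-1} \ll \eta_v \ll 1$. So there is a set of $O(G^{1+\epsilon})$ ideles $b$, each of norm $\asymp G^{-1}$, such that for each $x$ one of them has $|b|_v = \eta_v$ outside $S$ and $|b|_v \asymp \eta_v$ on $S$. Fix such a $b$.

For $v \notin S$, \eqref{eq:count} confines $x$ to at most $|b|_v^{-3}$ balls of radius $|b|_v$. For $v \in S$, the vector $x/t$ lies in a fixed compact subset of $W(k_v) \setminus 0$. The scheme $C \setminus 0$ is smooth of codimension two, so near each of its points two entries of $\Phi$ belong to a system of analytic coordinates. Hence $x/t$ is confined to $O(|b|_v^{-3})$ balls of radius $|b|_v$.

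Altogether $x$ lies in one of $O(G^3)$ translates of $\Bx(bt)$. Since $|bt| \asymp Y/G \gg 1$, each contains $O((Y/G)^5)$ rational points. The total is $\ll G^{1+\epsilon} G^3 (Y/G)^5 \ll Y^2 B^{1+\epsilon}$.
\end{proof}

\begin{corollary}\label{cor:upper}
We have $N(X(k), B) \ll B^{2+\epsilon}$. Moreover, for $1 \leq B \ll T^2$,
\begin{equation}\label{eq:tail}
\#\{x \in \cO_S^5 : \phi(x/t) \neq 0, \ H(P(x)) \leq B\} \ll T^2 B^{1+\epsilon}.
\end{equation}
\end{corollary}

\begin{proof}
It suffices to treat $H(P) \asymp B$, in which case $\lambda(P) \ll B^{1/2}$. Proposition \ref{prop:cusp} handles the points with $x_P \notin C$, and Lemma \ref{lem:lines}(a) handles the rest. This gives the first bound. By Lemma \ref{lem:plane}, the contribution to \eqref{eq:tail} is
\[
\ll \frac{T^2}{B} B^{2+\epsilon} + \sum_{\substack{H(P) \asymp B \\ x_P \notin C}} \frac{T}{\lambda(P)} \ll T^2 B^{1+\epsilon} + T B^{3/2+\epsilon},
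\]
where we used Proposition \ref{prop:cusp} in dyadic ranges of $\lambda(P)$.
\end{proof}

\section{Fourier transforms and a level of distribution}\label{sec:ld}

In this section, ideals are nonzero ideals of $\cO_S$. Let $\Psi_\fq$ be the indicator function of the condition $\Phi(x) \equiv 0 \pmod \fq$ on $(\cO_S/\fq)^5$. Its Fourier transform $\widehat{\Psi_\fq}$ is a function on $(\fq^{-1}/\cO_S)^5$, normalized so that $\omega(\fq) := \widehat{\Psi_\fq}(0)$ is the density of this condition. It factors over the prime powers dividing $\fq$.

We evaluate it at primes by writing the cone as a union of linear subspaces, a device also used in \cite{TT2}.

\begin{lemma}\label{lem:fourier}
Let $\fp$ have norm $q$, and regard $\xi$ as a linear form on $\F_q^5$. Then
\[
\widehat{\Psi_\fp}(\xi) =
\begin{cases}
q^{-2} & \text{if } \xi = 0, \\
\pm q^{-3} & \text{if the ternary quadratic form } \xi \circ \nu \text{ has rank } 2, \\
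0 & \text{otherwise.}
\end{cases}
\]
For all $e \geq 1$ we have $\omega(\fp^e) \leq 3 q^{\lfloor e/3 \rfloor - 2e}$.
\end{lemma}

\begin{proof}
The set $C(\F_q)$ is a union of $q^2 + q + 1$ lines through the origin. If $\xi$ vanishes on $\rho$ of them, then
\[
q^5 \widehat{\Psi_\fp}(\xi) = 1 + q\rho - (q^2 + q + 1) = q(\rho - q - 1).
\]
Here $\rho$ is the number of zeros of $\xi \circ \nu$ in $\PP^2(\F_q)$, and this form is nonzero when $\xi \neq 0$, by Lemma \ref{lem:geom}(a). A smooth conic or a double line has $q+1$ points, and a pair of distinct lines has $2q+1$ or $1$. This gives the formula.

Splitting according to the valuation $j$ of $x$ and using \eqref{eq:count}, we have
\[
\omega(\fp^e) \leq q^{-5 \lceil e/3 \rceil} + \sum_{0 \leq j < e/3} q^{-5j - 2(e - 3j)},
\]
which gives the last bound.
\end{proof}

The last bound implies that
\begin{equation}\label{eq:omega}
\sum_{\Nm\fq > Q} \omega(\fq) \ll Q^{-1+\epsilon}, \qquad \sum_{\substack{\Nm\fq \leq Q \\ \fq \text{ squarefull}}} \omega(\fq) \Nm\fq^2 \ll Q^{2/3+\epsilon}.
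\end{equation}
Indeed, the Euler product for $\sum_\fq \omega(\fq) \Nm\fq^{2-z}$ converges for $z > 1$, and its restriction to squarefull ideals converges for $z > \frac23$.

For $\Delta \geq 1$, let $\mathcal{F}_\Delta$ be a family of test functions on $W(k_S)$ with the following properties. They are supported in a fixed compact set, they are invariant under a fixed compact open subgroup at the finite places, and their derivatives of each order $j \geq 0$ are $O_j(\Delta^j)$. For $t = t(T)$, define $E(\fq, F)$ by
\begin{equation}\label{eq:defE}
\sum_{x \in \cO_S^5} \Psi_\fq(x) F(x/t) = |d_k|^{-5/2} \omega(\fq) T^5 \int_{W(k_S)} F + E(\fq, F).
\end{equation}
The passage from Lemma \ref{lem:fourier} to the following estimate uses the smoothing and Poisson summation argument of \cite{TT1}.

\begin{proposition}[Level of distribution]\label{prop:ld}
Uniformly in $T, Q, \Delta \geq 1$, we have
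\[
\sum_{\Nm\fq \leq Q} \, \sup_{F \in \mathcal{F}_\Delta} |E(\fq, F)| \ll \Delta^{5n} Q^{11/3+\epsilon}.
\]
\end{proposition}

\begin{proof}
Poisson summation gives
\[
|E(\fq, F)| \ll T^5 \sum_{0 \neq \xi \in \fq^{-1} \cO_S^5} |\widehat{\Psi_\fq}(\xi)| \, |\widehat F(t\xi)|.
\]
The function $\widehat F$ is supported in a fixed compact set at the finite places of $S$. It is $O_J((1 + r/\Delta)^{-J})$ for every $J$, where $r$ is the Euclidean length of the archimedean component. Applying \eqref{eq:box} to the ranges $r \leq 2^j \Delta$, we find for any ideal $\fa$ that
\begin{equation}\label{eq:dual}
\sum_{0 \neq \xi \in \fa^{-1} \cO_S^5} |\widehat F(t\xi)| \ll (\Delta^n \Nm\fa / T)^5.
\end{equation}

Write $\fq = \fq_1 \fq_2$ with coprime factors, where $\fq_1$ is squarefree and $\fq_2$ is squarefull. Using Lemma \ref{lem:fourier} at $\fq_1$ and the trivial bound at $\fq_2$, we have
\[
|\widehat{\Psi_\fq}(\xi)| \leq \omega(\fq_2) \Nm\fq_1^{-3} \sum_{\substack{\fr \mid \fq_1 \\ \xi \in \fr \fq^{-1} \cO_S^5}} \Nm\fr.
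\]
By \eqref{eq:dual} with $\fa = \fq \fr^{-1}$, it follows that
\[
|E(\fq, F)| \ll \Delta^{5n} \Nm\fq^5 \, \omega(\fq_2) \Nm\fq_1^{-3} \sum_{\fr} \Nm\fr^{-4} \ll \Delta^{5n} Q^2 \omega(\fq_2) \Nm\fq_2^3.
\]
There are $O(Q/\Nm\fq_2)$ choices of $\fq_1$, and \eqref{eq:omega} completes the proof.
\end{proof}

When $\Nm\fq$ is about $T$, the main terms in \eqref{eq:defE} add up to about $T^4$. Since $\frac{11}{3} < 4$, we may take moduli somewhat larger than $T$, as required.

For the main terms we need one more estimate. Let $\fc(x)$ be the ideal generated by the entries of $\Phi(x)$, and let
\[
\sigma(\fc) := \sum_\fd \mu(\fd) \omega(\fc\fd)
\]
be the density of the condition $\fc(x) = \fc$. By \eqref{eq:igusa} with $s = 2 - z$,
\[
\sum_\fc \sigma(\fc) \Nm\fc^{2-z} = \zeta_S(z) \cdot \frac{\zeta_S(3z-1)}{\zeta_S(2) \zeta_S(z+3)}.
\]
The second factor is a Dirichlet series converging absolutely for $\operatorname{Re} z > \frac23$, and it equals $1/\zeta_S(4)$ at $z = 1$. The classical count of ideals of norm at most $y$ has error $O(y^{1-1/n})$. Convolving the two gives
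\begin{equation}\label{eq:sigma}
\sum_{\Nm\fc \leq y} \sigma(\fc) \Nm\fc^2 = R y + O\big(y^{1 - \frac{1}{4n}}\big).
\end{equation}

\section{A weighted count, evaluated in two ways}\label{sec:twoways}

Let $B$ be large, and set
\[
\Delta = B^{\frac{1}{85n}}, \qquad T = (B\Delta)^{1/2}, \qquad G = T^3/B = B^{1/2} \Delta^{3/2}, \qquad t = t(T).
\]
Let $w \colon (0, \infty) \to [0,1]$ be a smooth function supported in $[\frac14, 2]$, with bounded total variation and with $w^{(j)} \ll_j \Delta^j$. Put $w_1(u) = u w(u)$. We study the sum
\begin{equation}\label{eq:defS}
\cS := \sum_{x \in \cO_S^5} \phi(x/t) \, w_1\Big( \frac{H(P(x))}{B} \Big) = \sum_{P \in X(k)} \theta(P) \, w_1\Big( \frac{H(P)}{B} \Big).
\end{equation}
Only $x \notin C$ occur, so the two expressions agree by Lemma \ref{lem:geom}(b). The main terms below have size $T^2 B = B^2 \Delta$.

\begin{proposition}\label{prop:first}
We have
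\[
\cS = \frac{\Delta}{|d_k|} \sum_{P \in X(k) \setminus Z} f_\phi(P) \, w\Big( \frac{H(P)}{B} \Big) + O(B^{2+\epsilon}).
\]
\end{proposition}

\begin{proof}
Put $Y = B^{1+\epsilon}/T$, and divide the points with $H(P) \asymp B$ into three classes.

{\itshape Those $P \notin Z$ with $\lambda(P) > Y$.} Here $\lambda'(P)/T \ll B^{-\epsilon}$. Since $T^2/B = \Delta$, Lemma \ref{lem:theta}(c) shows that $P$ contributes the same amount to both sides, up to $O_J(B^{-J})$ for every $J$. There are $O(B^{2+\epsilon})$ such points.

{\itshape Those $P$ with $\lambda(P) \leq Y$ and $x_P \notin C$.} This class contains all the remaining points outside $Z$. By Lemma \ref{lem:theta}(a), each contributes $O(T^2/B + T/\lambda(P))$ to either side. By Proposition \ref{prop:cusp} the total is
\[
\ll B^\epsilon (T^2 Y^2 + T Y B) \ll B^{2 + 3\epsilon}.
\]

{\itshape All other $P$.} These lie in $Z$, and satisfy $\lambda(P) > Y$ or $x_P \in C$. By Lemma \ref{lem:theta}(a) and (b), we have $\theta(P) \ll \Delta$, and $\theta(P) = 0$ unless $\lambda(P) \gg B/T = (B/\Delta)^{1/2}$. Lemma \ref{lem:lines}(b) bounds the number of such points by $O(B^{3/2} \Delta^3)$. They therefore contribute $O(B^{3/2} \Delta^4) = O(B^2)$.
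\end{proof}

\begin{proposition}\label{prop:second}
We have
\[
\cS = |d_k|^{-5/2} R \, B^2 \Delta \int_{X(k_S)} f_\phi \, d\tau_S \int_0^\infty w_1(u) \, du + O(B^{2+\epsilon}).
\]
\end{proposition}

\begin{proof}
Put $h(y) = \prod_{v \in S} h_v(\Phi(y_v))$. This function is smooth and $\asymp 1$ on the support of $\phi$, and for $x$ occurring in \eqref{eq:defS} we have
\begin{equation}\label{eq:height}
H(P(x)) = T^3 h(x/t) / \Nm\fc(x).
\end{equation}
The functions
\[
F_\fc(y) := \phi(y) \, w_1\big( G h(y) / \Nm\fc \big)
\]
vanish unless $\Nm\fc \asymp G$, and they form a family $\mathcal{F}_\Delta$ as in Section \ref{sec:ld}. Detecting the condition $\fc(x) = \fc$ by M\"obius inversion, we have
\[
\cS = \sum_\fc \sum_\fd \mu(\fd) \sum_{x \in \cO_S^5} \Psi_{\fc\fd}(x) F_\fc(x/t).
\]

{\itshape The terms with $\Nm\fd > \Delta$.} A vector $x$ occurring here has $\Nm\fc(x) \gg G\Delta$, and so $H(P(x)) \ll B/\Delta$ by \eqref{eq:height}. It occurs for $O(B^\epsilon)$ pairs $(\fc, \fd)$, since $\fc\fd \mid \fc(x)$ and $\Nm\fc(x) \ll T^3$. By \eqref{eq:tail}, these terms contribute $O(T^2 B^{1+\epsilon}/\Delta) = O(B^{2+\epsilon})$.

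{\itshape The terms with $\Nm\fd \leq \Delta$.} We apply \eqref{eq:defE} with $\fq = \fc\fd$. Each $\fq$ arises $O(B^\epsilon)$ times and has norm $\ll G\Delta = B^{1/2} \Delta^{5/2}$. By Proposition \ref{prop:ld}, the error terms add up to
\[
\ll B^{11/6+\epsilon} \Delta^{5n + 55/6} \ll B^{2+\epsilon},
\]
because $30n + 55 \leq 85n$. In the main terms we extend the sum to all $\fd$. By \eqref{eq:omega}, this costs $O(B^\epsilon T^5/(G\Delta)) = O(B^{2+\epsilon})$. Hence
\[
\cS = |d_k|^{-5/2} T^5 \int_{W(k_S)} \phi(y) \sum_\fc \sigma(\fc) \, w_1\Big( \frac{G h(y)}{\Nm\fc} \Big) dy + O(B^{2+\epsilon}).
\]

As $w_1$ has bounded variation, \eqref{eq:sigma} and partial summation show that the inner sum is
\[
\frac{R}{G h(y)} \int_0^\infty w_1(u) \, du + O\big(G^{-1 - \frac{1}{4n}}\big).
\]
We have $T^5/G = B^2 \Delta$ and $G^{1/(4n)} \geq \Delta$, so this last error contributes $O(B^2)$. Finally, Lemma \ref{lem:measure} gives $\int \phi(y) h(y)^{-1} dy = \int f_\phi \, d\tau_S$.
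\end{proof}

\section{Conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:lines}}\label{sec:conclusion}

{\bf Proof of Theorem \ref{thm:main}:} Thinness was proved in Lemma \ref{lem:geom}. Suppose first that the metric is smooth, and let $f \geq 0$ be a smooth function on $X(k_S)$.

We claim that $f = f_\phi$ for some $\phi$ as in \eqref{eq:theta}. No plane $U_P$ is contained in $C$, and $X(k_S)$ is compact. So we can find a test function $\phi_0 \geq 0$, with the required support, for which $f_{\phi_0}$ is everywhere positive. Then
\[
\phi(y) = \phi_0(y) \, f(P(y)) / f_{\phi_0}(P(y))
\]
has $f_\phi = f$.

Comparing Propositions \ref{prop:first} and \ref{prop:second} and using \eqref{eq:peyre}, we obtain
\[
\sum_{P \in X(k) \setminus Z} f(P) \, w\Big( \frac{H(P)}{B} \Big) = B^2 \int_{X(\A)} f \, d\tau \int_0^\infty u w(u) \, du + O(B^{2+\epsilon}/\Delta).
\]
Apply this to an upper and a lower approximation $w$ of the indicator function of $(\frac12, 1]$, each within $O(1/\Delta)$ of it in $L^1$. Then replace $B$ by $2^{-j} B$ and sum over $j \geq 0$. This proves \eqref{eq:main} for $f$, with error $O(B^{2 - \frac{1}{85n} + \epsilon})$. Taking $f = 1$ gives the second assertion of the theorem.

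The set $S$ may be enlarged at will, and smooth functions of finitely many places are uniformly dense among the continuous functions on $X(\A)$. So \eqref{eq:main} holds for all continuous $f$.

Finally, an arbitrary adelic metric can be approximated by a smooth one, changing it at finitely many places by factors uniformly close to $1$. This changes $H$ and $\tau$ by factors uniformly close to $1$, and \eqref{eq:main} follows in general. $\Box$

\bigskip
\noindent {\bf Proof of Theorem \ref{thm:lines}:} The upper bounds of Section \ref{sec:cusp} hold for any adelic metric, since all the resulting heights are comparable. Lemma \ref{lem:lines}(a) gives $c_{L_x} \ll H(x)^{-5/2}$, so that $\sum_L c_L$ converges.

Let $Z_Y$ be the union of the sets $L_x(k)$ with $H(x) \leq Y$. We claim that
\begin{equation}\label{eq:linetail}
N(Z \setminus Z_Y, B) \ll B^2/Y + B^{15/8+\epsilon}.
\end{equation}
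It suffices to treat $H(P) \asymp B$. The points with $\lambda(P) > B^{7/16}$ number $O(B^{15/8})$, by Lemma \ref{lem:lines}(b). Those with $\lambda(P) \leq B^{7/16}$ and $x_P \notin C$ number $O(B^{15/8+\epsilon})$, by Proposition \ref{prop:cusp}. Each remaining point lies on $L_{x_P}$ with $Y < H(x_P) \leq B^{7/16}$, and Lemma \ref{lem:lines}(a) applies. This proves \eqref{eq:linetail}.

Two distinct lines share at most one point, and a line meeting $X^\circ$ has only finitely many points outside it. Letting $B \to \infty$ and then $Y \to \infty$, we deduce that
\[
N(Z \cap X^\circ(k), B) = \Big( \sum_{L \cap X^\circ \neq \emptyset} c_L + o(1) \Big) B^2.
\]
This sum is nonempty by Lemma \ref{lem:geom}(c).

The adelic points of $X \setminus X^\circ$ form a closed set of measure zero. So \eqref{eq:main} gives $N(X^\circ(k) \setminus Z, B) \sim \frac12 \tau(X(\A)) B^2$, and adding the two counts proves the theorem. $\Box$

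\end{document}
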